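\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,latexsym}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Pa}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\oQ}{\overline{\Q}}
\newcommand{\Ah}{\mathcal{A}}
\newcommand{\Bh}{\mathcal{B}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\hO}{\hat{\Oh}}
\newcommand{\eB}{\mathfrak{B}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Spa}{\mathrm{Spa}\,}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\pr}{\mathrm{pr}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{construction}[theorem]{Construction}
\newenvironment{rem}{\noindent{\bf Remark}}{\medskip}
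\newenvironment{proof}{\noindent{\bf Proof}}{\mbox{}\hfill$\Box$\medskip}

\begin{document}
\title{Numerically flat bundles on rigid analytic spaces and parallel transport}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

In \cite{dw1} and \cite{dw2} Deninger and Werner attached representations of the fundamental group to vector bundles of degree zero on a $p$-adic curve which have potentially strongly semistable reduction. They conjectured that every semistable bundle has such a reduction. Their theory belongs to the $p$-adic Simpson correspondence of Faltings \cite{fa}, which Heuer \cite{he1} has extended to all smooth proper rigid analytic spaces. The correspondence identifies Higgs bundles with $v$-bundles, i.e.\ with vector bundles for the completed structure sheaf on the pro-\'etale site. The continuous representations of the fundamental group form a full subcategory of the $v$-bundles. The basic open problem of the theory is to describe this subcategory.

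The answer is known in rank one \cite{he3} and on abeloid varieties \cite{hmw}. A vector bundle comes from a representation if it has a model with numerically flat reduction, by \cite{dw3} on algebraic varieties and by W\"urthen \cite{wu} on rigid spaces. For curves Xu \cite{xu} has shown that a condition of this kind is necessary and sufficient. These results do not say when such models exist. Xu and Zhu \cite{xz} treat nilpotent Higgs bundles of rank two, for a suitable lifting of the curve, and point out that the problem is open even for vector bundles on curves. For general rigid spaces it has been difficult even to state a conjecture, see the introduction of \cite{he2}.

Let $X$ be any smooth proper rigid space over a finite extension of $\Q_p$. We prove:
\begin{quote}
\it A $v$-bundle $V$ on $X_{\C_p}$ comes from a continuous representation of the fundamental group if and only if it is numerically flat, i.e.\ if and only if $V$ and its dual are nef.
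\end{quote}
The space $X$ need not be algebraic. Nothing is assumed about its formal models or about the size of the Higgs field. For a numerically flat vector bundle we show moreover that its pullback to a finite \'etale covering has a model which is trivial modulo $p$. On projective varieties this applies to all bundles which are numerically flat in the usual sense. In dimension one we obtain conjecture 6 of \cite{dw2}, for every slope.

On a non-algebraic space, nefness cannot be tested on curves. For example, on the Hopf surface $(\mathbb{A}^2\setminus 0)/p^{\Z}$ the pullback of $\Oh_{\Pa^1}(1)$ is trivial on every curve and has vanishing rational Chern class. It does not come from a representation, because it has a non-zero section with zeros. We therefore define nefness by metrics on $\Oh_{\Pa(V)}(1)$, as Demailly, Peternell and Schneider \cite{dps} do on compact complex manifolds. Our theorem is the $p$-adic counterpart of their result that numerically flat bundles are successive extensions of unitary flat bundles, from which Cao, Deng and Matsumura \cite{cdm} have recently removed the K\"ahler hypothesis. The criterion is a condition on the $v$-bundle. For non-zero Higgs fields, and for non-algebraic $X$, we do not translate it into a condition on slopes.

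The idea of the proof comes from the argument of Lange and Stuhler \cite{ls}. Over a finite field, a bundle whose Frobenius pullbacks form a bounded family is eventually periodic, and a periodic bundle comes from a local system. The Higgs--de Rham flow of Lan, Sheng and Zuo \cite{lsz} rests on the same principle. Suppose that the transition matrices of $V$ have norm at most $\lambda$, where $\lambda$ is very close to $1$. We reduce them modulo $p$, move them to the tilt and apply Frobenius. They stay bounded for a large number of steps. If they stayed in a compact set, two of them would nearly agree, and Lang's theorem would give a local system modulo a small power of $p$.

Three things are needed to carry this out. First we must pass from metrics on $\Oh_{\Pa(V)}(1)$ to norms on $V$. For this we prove in section 3 a $p$-adic version of Berndtsson's theorem \cite{be} on the positivity of $V\otimes\det V$. It uses local cohomology in perfectoid coverings in the manner of Ma and Schwede \cite{ms}, and Andr\'e's flatness lemma. Secondly, the norms must not degenerate as $\lambda$ tends to $1$. This is achieved in section 5 by a limit argument modelled on the one of Uhlenbeck and Yau \cite{uy}. Finally, boundedness has to be improved to compactness. This is done in section 6. It depends on the fact, proved in section 4 with the method of Tate and Sen, that all Galois invariant norms can be approximated at one and the same finite level of a toric tower.

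\section{Numerically flat bundles}

Let $K$ be a finite extension of $\Q_p$, which we enlarge whenever this is convenient, and put $C=\C_p$. Let $X$ be a smooth, proper and geometrically connected rigid space of dimension $d$ over $K$. Points are points of Berkovich spaces, and geometric points have values in complete algebraically closed fields. For a function or a matrix $f$ on an affinoid space, $|f|$ is the supremum norm, and $f\equiv f'$ mod $p^a$ means $|f-f'|\le|p|^a$.

For an affinoid subdomain $U'$ of $U$ we write $U'\Subset U$ if $U'$ is relatively compact in $U$. Equivalently, the image of $\Oh(U)^\circ$ in the reduction of $\Oh(U')$ is integral over the residue field. In this case the restriction $\Oh(U)\to\Oh(U')$ is a compact operator. A point $y$ of a smooth space of dimension $d$ is called divisorial if the reduction of its residue field $\Hh(y)$ has transcendence degree $d$. These points are dense. They are the Shilov points of affinoid subdomains, and each of them is the only Shilov point of some rational subdomain.

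A $v$-bundle is a locally free $\hO$-module $V$ of finite rank $r$ on the pro-\'etale site \cite{s2} of $X_C$. On an affinoid perfectoid object it is given by a finite projective module, see \cite{kl2}, Theorem 3.5.8. A continuous representation $\rho:\pi_1(X_C)\to\GL_r(C)$ defines a $v$-bundle $V_\rho$ by descent from the universal pro-finite-\'etale covering $\tilde X$.

\begin{defn}\label{d1}
i) Let $U\subset X_C$ be affinoid. A semipositive metric on $V|_U$ is a family of functions $\varphi_x:V_x^*\to\mathbb{R}_{\ge0}$, indexed by the geometric points $x$ of $U$, of the following form. There are an affinoid perfectoid pro-finite-\'etale covering $\tilde U\to U$, an integer $n\ge1$ and finitely many sections $s_a\in\Sym^nV(\tilde U)$ without common zeros on $\Pa(V)$, such that
\[
\varphi_x=\max_a|s_a(\tilde x)|^{1/n}\quad\mbox{for all $\tilde x$ over $x$.}
\]
ii) The bundle $V$ is nef if there are finitely many affinoids $U_i$ whose interiors cover $X_C$ and which have the following property. For every $\lambda>1$ there are semipositive metrics $\varphi_i$ on $V|_{U_i}$ with $\varphi_i\le\lambda\varphi_j$ over $U_i\cap U_j$ for all $i,j$.

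iii) The bundle $V$ is numerically flat if $V$ and $V^*$ are nef.
\end{defn}

\begin{rem}
On any affinoid perfectoid object $U'$ over $U$, a semipositive metric is given by sections defined on $U'$ itself. Indeed, a small perturbation of the $s_a$ does not change $\varphi$, so we may assume that they are defined on a finite \'etale covering of $U'$. Then we replace them by suitable powers of the coefficients of their characteristic polynomials. For a vector bundle the same argument descends the sections to $U$.
\end{rem}

\begin{theorem}\label{main}
For a $v$-bundle $V$ on $X_C$ the following conditions are equivalent:

i) $V\cong V_\rho$ for a continuous representation $\rho:\pi_1(X_C)\to\GL_r(C)$.

ii) $V$ is numerically flat.

iii) $V$ and $\det V^*$ are nef.

\noindent If $V=E\otimes\hO$ for a vector bundle $E$ on $X_C$, they are also equivalent to:

iv) There are a finite \'etale covering $Y\to X_C$ and a vector bundle on a formal model of $Y$ which has generic fibre $E|_Y$ and is trivial modulo $p$.
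\end{theorem}

\begin{proof}
Assume i). Since $\pi_1(X_C)$ is compact, we may suppose that $\rho$ has values in $\GL_r(\Oh_C)$. If $e=(e_1,\dots,e_r)$ is the standard basis of $V_\rho$ on $\tilde X$, then $\max|e_a|$ defines a semipositive metric over every small affinoid. Hence $V_\rho$ is nef. Applying this to $\rho^*$ and $\det\rho^*$ as well, we get ii) and iii).

Conversely, assume ii) or iii). By proposition \ref{unit} and theorem \ref{frob}, the bundle $V$ contains an $\hO^+$-lattice which becomes trivial modulo some $p^\epsilon$ on a finite \'etale covering. The same is clearly true under iv). Lemma \ref{lift} below then gives i).

It remains to deduce iv) from i). Choose $Y$ such that $\rho\equiv1$ mod $p^4$ on $\pi_1(Y)$. Let $y\in Y$, and let $\Omega$ be the completed algebraic closure of $\Hh(y)$. Then $e$ gives a basis of $E(y)\otimes\Omega$ which the Galois group of $\Hh(y)$ fixes modulo $p^4$. Let $\Lambda$ be its $\Oh_\Omega$-span. By Ax's theorem \cite{ax}, every $c\in\Omega$ has distance at most $|p|^{-2}\sup_\sigma|\sigma c-c|$ from $\Hh(y)$.

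We show by induction on $r$ that $\Lambda$ has a basis in $E(y)$. Let $0\ne v\in E(y)$. Choose $c\in\Omega$ such that $cv\in\Lambda$ has a coordinate equal to $1$, say the first. Then $\sigma c/c\equiv1$ mod $p^4$, hence $|c|\in|\Hh(y)|$. So we may assume that $v$ is primitive in $\Lambda$. The images of $e_2,\dots,e_r$ form a basis of $\Lambda/\Oh_\Omega v$, and by induction this quotient has a rational basis. Lift one of its members to $w$ in the span of $e_2,\dots,e_r$. Looking at the first coordinate we find $\sigma w-w\in p^4\Oh_\Omega v$. By Ax's theorem $w+\Oh_\Omega v$ contains a rational vector. This completes the induction.

Applying Ax's theorem to the coordinates of $e$ in a rational basis of $\Lambda$, we find a basis of $E(y)$ congruent to $e$ mod $p^2$. By continuity, $E$ has a basis congruent to $e$ mod $p$ on an affinoid neighbourhood of $y$. Finitely many of these neighbourhoods cover $Y$, and the transition matrices are $\equiv1$ mod $p$. By Raynaud's theory this covering comes from an open covering of a formal model on which the transition matrices are defined and trivial modulo $p$.
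\end{proof}

The next lemma is essentially known, cf.\ \cite{fa}, \S\,5 and \cite{wu}, \S\,3.

\begin{lemma}\label{lift}
Let $V^+$ be a locally free $\hO^+$-module of rank $r$ on $X_C$, and let $0<\epsilon\le1$ be rational. If $V^+/p^\epsilon$ is trivial on a finite \'etale covering, then $V^+[1/p]\cong V_\rho$ for some $\rho$.
\end{lemma}

\begin{proof}
Let $e$ be a basis of $V^+/p^a$ on a finite \'etale covering $Y$, where $a\ge\epsilon$. The obstruction to lifting $e$ modulo $p^{a+\epsilon}$ lies in $H^1(Y,\Oh^+/p^\epsilon)^{r^2}$. By \cite{s2}, Theorem 5.1, the map $H^1(Y,\F_p)\otimes\Oh_C/p^\epsilon\to H^1(Y,\Oh^+/p^\epsilon)$ is an almost isomorphism. Hence $p^{\epsilon/3}$ times the obstruction vanishes on a finite \'etale covering of $Y$. On this covering, $e$ mod $p^{a-\epsilon/3}$ lifts to a basis modulo $p^{a+2\epsilon/3}$. Iterating, we obtain a basis of $V^+$ on $\tilde X$. Since $\hO(\tilde X)=C$, the fundamental group acts on this basis by constant matrices. The action is continuous by construction.
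\end{proof}

\section{Positivity of direct images}

Let $\Omega$ be a complete algebraically closed extension of $\Q_p$. For a bounded subset $S$ of a finite-dimensional $\Omega$-vector space we define the gauge
\[
\|v\|_S=\inf\Big\{\max|c_a|\;:\;v=\sum c_as_a,\ s_a\in S\Big\}.
\]
It is a norm on the span of $S$, and it is infinite elsewhere.

Let $M$ be an $\Omega$-vector space of dimension $r$ and put $A=\Sym\,M$. Consider $\varphi=\max|s_a|^{1/n}$, where the $s_a\in\Sym^nM$ have no common zero on $\Pa(M)$. Let $\D$ be the affinoid $\{\varphi\le1\}$ in $M^*$. By Noether normalization for the graded algebra generated by the reductions of the $s_a$ on $\D$, we may assume that there are exactly $r$ sections $s_1,\dots,s_r$. Let $H$ be the $r$-th local cohomology of $A$ at the origin. Fix $k\ge0$. The graded piece $H_{-r-k}$ is canonically dual to
\[
M(k)=\Sym^kM\otimes\det M .
\]

Choose a basis $x_1,\dots,x_r$ of $M$. For a power $q$ of $p$ put $\xi_i=x_i^{1/q}$ and $A_q=\Omega[\xi]$. We give $A_q$ the supremum norm $\|\cdot\|$ over $\D$, with unit ball $A_q^\circ$. The completion $\Ah$ of $\bigcup A_q$ is the ring of an affinoid perfectoid space $\D_\infty$. The local cohomology $H(q)$ of $A_q$ contains $H$, and it has as a basis the monomials in $\xi$ with all exponents negative. For $f\in A_q$ and $\eta\in H(q)$ let $\langle f,\eta\rangle_q$ be the coefficient of $(\xi_1\cdots\xi_r)^{-1}$ in $f\eta$. Put
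\[
N_q(\eta)=\inf\{\|h\|\;:\;h\in A_q,\ l\ge1,\ \eta=[h/(s_1\cdots s_r)^l]\}.
\]
Thus $N_q$ is defined by the image of $H^r_{(s)}(A_q^\circ)$. Characteristic polynomials over $\Omega[s]$ show that every homogeneous element of positive degree in $A_q^\circ$ has a power in $(s)A_q^\circ$. Hence $N_q$ does not change if $s$ is replaced by another system of $r$ homogeneous elements of $A_q$ defining $\varphi$. The decomposition by degrees is orthogonal for $\|\cdot\|$ and for $N_q$.

\begin{lemma}\label{dual}
Let $\lambda>1$. If $q$ is large, then for every $f\in A_q$ the norm of the functional $\langle f,\cdot\rangle_q$ with respect to $N_q$ lies between $\lambda^{-2}\|f\|$ and $\lambda\|f\|$.
\end{lemma}

\begin{proof}
By the approximation lemma \cite{s1}, Lemma 6.5, there are homogeneous polynomials $g_1,\dots,g_r\in\Omega^\flat[x]$ of some common degree $e$ with $\varphi^e=\max|g_i^\sharp|$. Write $g_i=\sum c_{ij}x_j$ by distributing the monomials of $g_i$. As the $g_i$ define a graded complete intersection, $\Omega^\flat[x]$ has a homogeneous basis $a_1,\dots,a_N$ over $\Omega^\flat[g]$ in which $a_N=\det(c_{ij})$ has degree $r(e-1)$ and the other members have smaller degree. If $\tau$ denotes the coefficient of $a_N$, there are $b_j$ with $\tau(a_ib_j)=\delta_{ij}$.

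For a polynomial $P$ over $\Omega^\flat$, let $P'$ be obtained by replacing each coefficient $c$ by $(c^{1/q})^\sharp$. If $P$ is fixed and $q$ is large, then on $\D_\infty$ we have
\begin{equation}\label{e1}
P'(\xi)\equiv(P^{1/q})^\sharp\bmod p^{1/2}\quad\mbox{and}\quad\|P'(\xi)\|\le\lambda .
\end{equation}
Put $\sigma_i=g_i'(\xi)$. By \eqref{e1} and homogeneity, $\max|\sigma_i|=\varphi^{e/q}$. So we may compute $N_q$ with $\sigma$. Write $a_i',b_j'$ for $a_i'(\xi),b_j'(\xi)$, except that we take $a_N'=\det(c_{ij}'(\xi))$. This element also satisfies \eqref{e1}. We claim that for large $q$ and all polynomials $G_i$ over $\Omega$, with Gauss norms $|G_i|$, we have
\begin{equation}\label{e2}
\lambda^{-1}\max|G_i|\le\Big\|\sum G_i(\sigma)a_i'\Big\|\le\lambda\max|G_i| .
\end{equation}
The second inequality is clear. For the first, assume $\max|G_i|=1$ and choose $Q_i$ over $\Oh_{\Omega^\flat}$ with $Q_i'\equiv G_i$ mod $p$. Modulo $p^{1/3}$, the sum is then congruent to $((\sum Q_i(g)a_i)^{1/q})^\sharp$. The norm of $\sum Q_i(g)a_i$ has a positive lower bound independent of the $Q_i$, since the supremum norm of a reduced affinoid algebra is a complete norm. Taking $q$-th roots gives the claim.

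By \eqref{e2} and a comparison of Hilbert series, the $a_i'$ form a basis of $A_q$ over $\Omega[\sigma]$. Let $\tau'$ be the coefficient of $a_N'$. Applying \eqref{e1} and \eqref{e2} to the expansions of the products $a_ib_j$, we get $|\tau'(a_i'b_j')-\delta_{ij}|<1$ for large $q$. Therefore
\[
\lambda^{-2}\|f\|\le\sup_h|\tau'(fh)|/\|h\|\le\lambda\|f\| .
\]
Finally, $\langle f,[h/(\sigma_1\cdots\sigma_r)^l]\rangle_q$ is the coefficient of $(\sigma_1\cdots\sigma_r)^{l-1}$ in $\tau'(fh)$. For degree reasons this reduces to the identity $[a_N'/\sigma_1\cdots\sigma_r]=[1/\xi_1\cdots\xi_r]$, which is the transformation rule in local cohomology. Multiplying $h$ by monomials in $\sigma$, we obtain in this way every coefficient of $\tau'(fh)$. The lemma follows.
\end{proof}

\begin{construction}\label{beta}
The decreasing limit $N_\varphi=\lim N_q$ is a norm on $H_{-r-k}$. Let $\beta_\varphi$ be the dual norm on $M(k)$. It does not depend on the basis $x$. If $\varphi\le\lambda\varphi'$, then $\beta_{\varphi'}\le\lambda^{r+k}\beta_\varphi$.
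\end{construction}

\begin{proof}
The graded pieces are finite-dimensional, so lemma \ref{dual} gives
\begin{equation}\label{e3}
N_\varphi(\eta)=\lim_q\,\sup_f|\langle f,\eta\rangle_q|/\|f\| ,
\end{equation}
where $f\in A_q$ runs through the homogeneous elements of degree $r+k-r/q$ in $x$. Taking monomials for $f$ we see that $N_\varphi$ is a norm. The last assertion also follows from \eqref{e3}.

For large $l$ write $\eta=[h_l/(s_1\cdots s_r)^l]$ with $h_l\in A$. Since $s$ is a regular sequence in each $A_q$, the number $N_\varphi(\eta)$ is the infimum over $l$ of the distance from $h_l$ to the ideal $(s_1^l,\dots,s_r^l)\Ah$. Let $x'$ be a second basis, with ring $\Ah'$. Let $\Bh$ be the universal perfectoid algebra over $\Oh(\D)$ with compatible $p$-power roots of all $x_i$ and $x_i'$. It arises from $\Ah$, and also from $\Ah'$, by adjoining roots of finitely many elements. Andr\'e's flatness lemma (\cite{an}; \cite{bh}, Theorem 2.3) says that $\Ah^\circ\to\Bh^\circ$ is then almost faithfully flat modulo every power of $p$. Hence it is almost injective modulo $(c,s_1^l,\dots,s_r^l)$ for every $0\ne c\in\Oh_\Omega$. After clearing denominators, it follows that the distance is the same in $\Ah$ and in $\Bh$. The same holds for $\Ah'$.
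\end{proof}

Now we let $\varphi$ vary in a family. For a set $S$ of sections and a geometric point $z$, we write $\|\cdot\|_{S,z}$ for the gauge of the set of values $S(z)$.

\begin{theorem}\label{bern}
Let $R$ be a perfectoid $C$-algebra and $M$ a free $R$-module of rank $r$. Let $\varphi=\max|s_a|^{1/n}$ for finitely many $s_a\in\Sym^nM$ without common zeros on $\Pa(M)$. Fix $\lambda>1$ and finitely many geometric points of $\Spa R$. Then there is a bounded set $S\subset M(k)$ such that $\beta_{\varphi_z}\le\|\cdot\|_{S,z}$ at every geometric point $z$, and $\|\cdot\|_{S,z}\le\lambda\beta_{\varphi_z}$ at the given ones.
\end{theorem}

\begin{proof}
Choose a basis $x$ and define $\D_\infty$ and $\Ah$ over $R$ as before. The space $\D_\infty$ is a rational subdomain of a perfectoid polydisc of some radius $c\ge1$, and it contains a smaller polydisc. For $f\in\Ah^\circ$ let $w_q(f)\in M(k)$ be the functional which sends a monomial $\eta\in H_{-r-k}$ to the coefficient of $(x_1\cdots x_r)^{-1/q}$ in $f\eta$. The set $w_q(\Ah^\circ)$ is bounded.

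Consider the fibre over a geometric point $z$. For $f\in A_{q'}^\circ$ and $q'\ge q$ we have
\[
w_q(f)(\eta)=\langle f\cdot(x_1\cdots x_r)^{1/q-1/q'},\eta\rangle_{q'} .
\]
Letting $q'$ tend to infinity in lemma \ref{dual}, we get $\beta_{\varphi_z}(w_q(f))\le c^{r/q}$. By continuity this holds on the whole unit ball $\Ah_z^\circ$ of the fibre.

On the other hand, $\Ah^\circ\hat\otimes_{R^\circ}\Oh_\Omega\to\Ah_z^\circ$ is an almost isomorphism by \cite{s1}, Proposition 6.18 and its proof. Hence the dual of the gauge of $w_q(\Ah^\circ)$ at $z$ is at least the supremum in \eqref{e3}. For large $q$, a suitable scalar multiple of $w_q(\Ah^\circ)$ therefore has the required properties.
\end{proof}

\section{Invariant norms in toric towers}

By a chart we mean a finite disjoint union $W$ of affinoids, each with a map to the torus with coordinates $t_1,\dots,t_d$ which is a composition of rational embeddings and finite \'etale maps. Let $W_m$ be obtained by adjoining the $p^m$-th roots of the $t_i$. It is again a chart. Over a perfectoid field containing $\mu_{p^\infty}$, the limit $W_\infty$ is affinoid perfectoid, with Galois group $\Gamma=\Z_p^d$ over $W$.

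Rational subdomains and finite \'etale coverings are not affected by tilting or by completed perfection, see \cite{s1} and \cite{kl1}, \S\,3. Hence the tilt of $W_\infty$ is the completed perfection of an affinoid which is \'etale over a torus. In particular its Shilov boundary is finite. So only finitely many points of $W_\infty$ lie over a divisorial point of $W$, and we call them divisorial as well. We consider two cases.

\medskip
\noindent(A) The base field is a complete algebraically closed extension of $C$. We put $R=\hO(W_\infty)$, $R_m=\Oh(W_m)$, $G=\Gamma$ and $t=(t_1,\dots,t_d)$.

\medskip
\noindent(B) The chart is defined over $K$. Let $K_\infty$ be the completion of $K(\mu_{p^\infty})$. Let $R$ be the tilt of $\hO(W_{\infty,K_\infty})$, and put $G=\Gamma\rtimes\Gal(K_\infty/K)$. Then $R$ is the completed perfection of a $G$-stable affinoid algebra $R_0$ over the field of norms of $K_\infty/K$, and $R_0$ is \'etale over the torus. We put $R_m=R_0^{1/p^m}$. The elements $t_0=(1,\zeta_p,\dots)$ and $t_1^\flat,\dots,t_d^\flat$ form a $p$-basis of $R_0$, which we write as $t=(t_0,\dots,t_d)$.

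\medskip
The following estimates go back to Tate and Sen, cf.\ \cite{bc} and \cite{kl2}.

\begin{lemma}\label{tate}
i) Every $f\in R$ has a unique expansion $f=\sum f_\alpha t^\alpha$ with $f_\alpha\in R_m$ tending to zero, where the exponents lie in $\Z[1/p]\cap[0,p^{-m})$. We have $|f_\alpha|\le\kappa_m|f|$ with $\kappa_m\to1$. The projection $\pr_m:f\mapsto f_0$ commutes with $G$.

ii) For every open subgroup $G'$ there are constants $\kappa_m'\to1$ with
\[
|f-\pr_mf|\le\kappa'_m\max_{\gamma\in G'}|\gamma f-f| .
\]

iii) In case (B), the operator norm of $\gamma-1$ on $R_m$ tends to zero as $\gamma\to1$.

iv) Let $\Hh$ be the residue field at a divisorial point of $W_\infty$, and let $\Hh_m$ be the closed subfield generated by $R_m$. Then i)--iii) hold for $\Hh$, for the $\Hh_m$ with $m$ large, and for the stabilizer of the point.
\end{lemma}

We call the $f_\alpha$ the components of level $m$ of $f$.

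\medskip
\begin{proof}
In case (A), part i) is \cite{s2}, Lemma 4.5. For ii) take $l\le m$ with $p^l\Gamma\subset G'$, and expand $f$ at level $l$. Each term which is not of level $m$ is multiplied by a root of unity of order $>p^{m-l}$ under one of the generators of $p^l\Gamma$. So we can take $\kappa_m'=\kappa_l|\zeta_{p^{m-l+1}}-1|^{-1}$ with $l=[m/2]$.

In case (B) we have $R_0=\bigoplus R_0^p\,t^\beta$, where $0\le\beta_i<p$, and the projections are bounded. Iterating, we get i) with $\kappa_m=\kappa_0^{1/p^m}$. The kernel of $\pr_m$ is $G$-stable because $G$ acts $\Z_p$-linearly on the exponents. Part iii) holds because $R_0^\circ$ is topologically generated by finitely many elements, each with a continuous orbit map. Let $\ell(\gamma)$ be the norm of $\gamma-1$ on $R_0$. The decomposition of $R_0$ gives $\ell(\gamma)\le c\max(|\gamma t-t|,\ell(\gamma)^p)$ for a constant $c$. Hence $\ell(\gamma)\le c|\gamma t-t|$ for $\gamma$ near $1$.

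For large $k$ the group $G'$ contains elements $\gamma_0,\dots,\gamma_d$ such that $\gamma_i$ multiplies $t_i$ by $t_0^{p^k}$ and fixes the other $t_j$. Put $u=|t_0-1|^{p^k}$. Consider $w=\sum_{\beta\ne0}w_\beta^pt^\beta$ in $R_0$. Then
\[
\gamma_iw-w=\sum(t_0^{p^k\beta_i}-1)w_\beta^pt^\beta+\sum(\gamma_iw_\beta-w_\beta)^p\gamma_i(t^\beta).
\]
Take $\beta$ with $|w_\beta|$ maximal and $i$ with $\beta_i\ne0$. The first sum has norm at least a fixed multiple of $u|w_\beta|^p$, and the second has norm at most $(cu)^p|w_\beta|^p$. For $k$ large we obtain $\max_i|\gamma_iw-w|\ge c'|w|$ with $0<c'\le1$ independent of $w$. Now write $f-\pr_mf=\sum_{j>m}(\pr_j-\pr_{j-1})f$, and apply this estimate to the $p^j$-th power of the $j$-th term. We get ii) with $\kappa_m'=\kappa_m(c')^{-1/p^m}$.

For iv), the point is the only Shilov point in the preimage of a rational subdomain of some $W_m$ in case (A), or of $\Spa R_0$ in case (B). Parts i) and iii) for this subdomain extend to fractions. The proof of ii) used only i) and iii).
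\end{proof}

\begin{prop}\label{reg}
Let $\Hh$ be as in lemma \ref{tate}, and let $G_1$ be an open subgroup of the stabilizer of the point. In case (B) let $G_1$ act on $\Hh^r$ coordinatewise. In case (A) let it act by $v\mapsto\Theta_\gamma\gamma(v)$, for a fixed continuous homomorphism $\Theta:\Gamma\to\GL_r(R_0)$. Then the following hold simultaneously for all $G_1$-invariant norms $\|\cdot\|$ on $\Hh^r$.

i) For every $m$ and $\delta>0$ there is an open subgroup $G'$ with $\|\gamma v-v\|\le\delta\|v\|$ for all $\gamma\in G'$ and $v\in\Hh_m^r$.

ii) Let $\lambda>1$. If $m$ is large, the components of level $m$ of every $v\in\Hh^r$ satisfy $\|v_\alpha\|\le\lambda\|v\|$.
\end{prop}

\begin{proof}
i) Fix $j$ with $p^j\ge r$. In case (A), all $\gamma$ near $1$ act $\Hh_m$-linearly on $\Hh_m^r$, with eigenvalues $\equiv1$ mod $p$. They are isometries, so by Cayley--Hamilton $(\gamma-1)^r$ has operator norm $\le|p|$. Hence $\gamma^{p^{j+i}}-1$ has norm $\le|p|^{i+1}$.

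In case (B) let $\pi$ be a uniformizer of $\Hh_m$, and let $\Lambda$ be the unit ball in $\Hh_m^r$. Let $\gamma$ lie in an open pro-$p$ subgroup for which $\gamma-1$ has norm $\le|\pi|$ on $\Hh_m$. Then $\gamma$ acts linearly and unipotently on $\Lambda/\pi\Lambda$. Therefore $\gamma^{p^j}-1$ maps $\pi^n\Lambda$ into $\pi^{n+1}\Lambda$ for all $n$. Its $p^i$-th power $\gamma^{p^{j+i}}-1$ has norm $\le|\pi|^{p^i-1}$. In both cases the powers $\gamma^{p^{j+i}}$ fill a neighbourhood of $1$.

ii) In case (A) the commuting matrices $\Theta_\gamma$ become triangular over a finite extension of $\Hh_0$. This extension is a residue field of another chart, and invariant norms extend by base change. So in both cases we may assume that $\Theta$ is upper triangular, where $\Theta=1$ in case (B).

A basis $(b_a)$ is called $\lambda$-orthogonal if $\max\|c_ab_a\|\le\lambda\|\sum c_ab_a\|$ for all $c_a$. If such a basis lies in $\Hh_m^r$, then $\|v_\alpha\|\le\lambda\kappa_m\|v\|$. So it suffices to find, for each $\lambda>1$, a level $m$ such that every invariant norm has a $\lambda$-orthogonal basis in $\Hh_m^r$. We use induction on $r$.

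The stable subspace $\Hh^{r-1}$ has a $\lambda$-orthogonal basis $b_1,\dots,b_{r-1}$ of some fixed level $l$. Let $\chi(\gamma)$ be the last diagonal entry of $\Theta_\gamma$, and fix $\delta<\lambda^{-2}$. By i) there is an open subgroup $G'$, independent of the norm, on which $\|\gamma b_a-b_a\|\le\delta\|b_a\|$ and $|\chi(\gamma)-1|\le\delta$. Choose $m\ge l$ with $\kappa_m,\kappa_m'\le\lambda$. Then $\pr_m$ has norm $\le\lambda^2$ on $\Hh^{r-1}$.

Let $v$ have last coordinate $1$ and norm at most $\lambda$ times its distance from $\Hh^{r-1}$. Put $w=v-\pr_mv=\sum w_ab_a$, so that $\pr_mw_a=0$. For $\gamma\in G'$ we have $\gamma v-\chi(\gamma)v\in\Hh^{r-1}$, hence
\[
\|\gamma w-\chi(\gamma)w\|=\|(1-\pr_m)(\gamma v-\chi(\gamma)v)\|\le\lambda^2\|v\| .
\]
Put $\mu=\max\|w_ab_a\|$. The vector on the left differs from $\sum(\gamma w_a-w_a)b_a$ by at most $\delta\mu$. By lemma \ref{tate}, ii) the latter sum has norm $\ge\lambda^{-2}\mu$ for some $\gamma\in G'$. Therefore $\|w\|\le\mu\le\lambda^4\|v\|$. It follows that $b_1,\dots,b_{r-1},\pr_mv$ is a $\lambda^6$-orthogonal basis of level $m$.
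\end{proof}

We also need a version of the two constants theorem.

\begin{lemma}\label{izumi}
Let $W'\Subset W$ be charts over $K$, and let $z$ be a divisorial point in a connected component $W''$ of $W_C'$. There is a number $0<\theta\le1$ with the following property. If $\psi=\sup|f|$, where $f$ runs through a bounded $\Gamma$-stable subset of $\hO(W_{\infty,C})$, then
\[
\sup_{W''}\psi\le\psi(z)^\theta\,(\sup_{W_C}\psi)^{1-\theta}.
\]
\end{lemma}

\begin{proof}
We may assume that $W''$ is defined over $K$ and that $z$ is the only point over its image in $W$. The ring $\Oh(W)^\circ$ is normal and excellent. As $W''$ is connected and relatively compact, it specializes to a single closed point. The point $z$ and the Shilov points of $W''$ give divisorial valuations with this centre. By the theorem of Izumi and Rees, any two divisorial valuations centred at the maximal ideal of an excellent analytically irreducible local domain are bounded by multiples of each other, see \cite{hs}, Theorem 1.2.

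This gives the inequality for $\psi=|f|$ with $f\in\Oh(W)$, up to a constant factor. Expanding in a Banach basis of $C$ over $K$, we get the same for $f\in\Oh(W_C)$. The factor is removed by taking powers of $f$. For $f\in\Oh(W_{m,C})$ we have $\max_\gamma|\gamma f|=\max_i|c_i|^{1/i}$, where the $c_i\in\Oh(W_C)$ are the coefficients of the characteristic polynomial. The general case follows by passing to uniform limits and suprema.
\end{proof}

\section{Almost unitary systems of sections}

An atlas is a chart $Z$ over $K$ with an \'etale map to $X$, together with rational subdomains
\[
Z^0\Subset Z^1\Subset\dots\Subset Z^N=Z
\]
such that $Z^0\to X$ is surjective. Since $X$ is proper, atlases exist for every $N$, and they can be built from arbitrarily small neighbourhoods of points, cf.\ \cite{s2}, Lemma 5.3. We may always replace $Z$ by $Z_m$. In this section the towers $Z_\infty$ are formed over $C$ unless another field is named.

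Let $V$ satisfy condition ii) or iii) of theorem \ref{main}. Choose an atlas with $N=r+2$ which refines the two coverings given by definition \ref{d1}, and such that $V$ is free on $Z_\infty$. After replacing $Z$ by some $Z_m$, the constant $\kappa_0$ of lemma \ref{tate} is at most $2$, and $\Gamma$ acts trivially on a basis modulo any prescribed power of $p$. By Sen's successive approximation, which is the local Simpson correspondence (\cite{fa}, Theorem 3; see also \cite{he2}), we can then change the basis so that $\Gamma$ acts on it through a homomorphism $\Theta:\Gamma\to\GL_r(\Oh(Z_C))$. We write sections of $V$ as columns in this basis.

Let $\Sigma\subset X_C$ be the finite set of images of the Shilov points of all $(Z^j\times_XZ^j)_C$. It contains the images of the Shilov points of the $Z^j_C$. For $y\in\Sigma$ let $\Omega_y$ be the completed algebraic closure of $\Hh(y)$, and fix a norm $|\cdot|$ on the geometric fibre $V_y$. A lift of $y$ is an $\Omega_y$-valued point of $Z^j_\infty$ over this geometric point. The lifts form finitely many $\Gamma$-orbits. Supremum norms on $Z_\infty^j$ and on $Z^j_\infty\times_XZ_\infty^j$ can be computed at lifts. If the images in $X_C$ of two connected components of $Z^j_{m,C}$ meet, then some $y\in\Sigma$ has a lift over each of them.

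\begin{defn}\label{sys}
A $\lambda$-system on $Z^j$ is a bounded set $S\subset V(Z^j_\infty)$ such that $\|\cdot\|_{S,z}\le\lambda\|\cdot\|_{S,z'}$ on $V_y$ for all $y\in\Sigma$ and all lifts $z,z'$ of $y$. It is full if $S(z)$ always spans $V_y$. It is $B$-bounded if $B^{-1}|v|\le\|v\|_{S,z}\le B|v|$ for all lifts $z$ and all $v$ in the span of $S(z)$.
\end{defn}

Bounded unions and $\Gamma$-translates of $\lambda$-systems are $\lambda$-systems. So we can always pass to a $\Gamma$-stable one.

\begin{lemma}\label{exist}
The bundles $V$ and $\det V^*$ have full $\lambda$-systems on $Z$ for every $\lambda>1$.
\end{lemma}

\begin{proof}
On each piece of $Z_\infty$ apply theorem \ref{bern} to the corresponding metric $\varphi_i$ and to one lift in each $\Gamma$-orbit. Then take all $\Gamma$-translates. By construction \ref{beta}, the resulting gauges at two lifts of the same point are as close as we wish. With $k=1$ we get systems for $V\otimes\det V$. With $k=0$, applied to the nef bundle $V^*$ or $\det V^*$, we get systems for $\det V^*$. Products of sections give systems for $V$.
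\end{proof}

\begin{prop}\label{bound}
There is a constant $B$ such that $V$ and $\det V^*$ have full $B$-bounded $\lambda$-systems on $Z^2$ for every $\lambda>1$.
\end{prop}

\begin{proof}
We give the proof for $V$; the one for $\det V^*$ is the same. At first we allow extensions of the base. By this we mean a complete algebraically closed field $L\supset C$, together with such fields $\Omega'_y$ and isometric embeddings $\Omega_y\otimes_CL\to\Omega_y'$. Definition \ref{sys} makes sense over $L$.

Fix a non-principal ultrafilter on the natural numbers. The bounded sequences in $L$ and in $\Omega'_y$, modulo those tending to zero along the ultrafilter, form another such extension. We denote its base field by $L^*$, and we call the class of a sequence its limit. Let $(f_\nu)$ be a bounded sequence in $\Oh(Z^j_{m,L})$. On $Z_m^{j-1}$ we can write $f_\nu=\sum_ia_{\nu i}h_i$, with bounded $a_{\nu i}\in L$ and fixed $h_i\to0$, because restriction is compact. Taking limits of the coefficients gives a function on $Z^{j-1}_{m,L^*}$. Its value at a lift $z$ is the limit of the $f_\nu(z)$.

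We say that rank $k$ is reached if there are an extension $L$, an index $j\ge r+2-k$ and subspaces $F_y\subset V_y$ of dimension $k$ with the following properties:

\smallskip
a) For some $l$ there is a submodule $F\subset\Oh(Z^j_{l,L})^r$ with torsion-free quotient whose values at each lift of $y$ span $F_y$.

b) For some $B$ and all $\lambda>1$ there is a $B$-bounded $\lambda$-system on $Z^j_L$ spanning the $F_y$.

\smallskip
\noindent Rank $0$ is reached. Suppose that rank $k<r$ is reached. We show that a larger rank is reached.

Write $R_m=\Oh(Z^j_{m,L})$, and let $P$ be a matrix over $R_l$ with kernel $F$. Its kernel at a lift of $y$ is $F_y$, since $y$ is divisorial. Put $\lambda_\nu=1+1/\nu$. By lemma \ref{exist} there are full $\Gamma$-stable $\lambda_\nu$-systems $S_\nu$ on $Z_L^j$. We scale them so that
\[
1/2\le\sup_{s\in S_\nu}|Ps|\le1 .
\]
For a lift $z$ of $y$, consider the limits of sequences $v_\nu\in V_y/F_y$, where $v_\nu$ lies in the image of the unit ball of $\|\cdot\|_{S_\nu,z}$. They form a bounded set. Since $\lambda_\nu\to1$, its gauge $\|\cdot\|_y$ does not depend on $z$. Let $F_y'/F_y$ be its span. By the normalization, $F_y'\ne F_y$ for at least one $y$.

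By proposition \ref{reg}, ii) there is for each $n$ a level $m_n\ge l$, independent of $\nu$, such that the components of level $m_n$ of the elements of $S_\nu$ have $\|\cdot\|_{S_\nu,z}$ at most $\lambda_n$ at all lifts. Conversely, each element of $S_\nu$ is a combination of its components with coefficients of absolute value $1$. For each such component $s$ choose $s'\in R_{m_n}^r$ with
\[
Ps'=Ps\quad\mbox{and}\quad|s'|\le B_1 .
\]
Here $B_1$ can be taken independent of $\nu$ and $n$. Namely, we expand $s$ at level $l$ and use that $P$ has closed image over $R_l$. Let $S_n^*$ be the set of limits on $Z^{j-1}_{L^*}$ of sequences $(s'_\nu)$, where $s'_\nu$ comes from $S_\nu$ in this way.

The image of $S_n^*(z)$ in $V_y/F_y$ has gauge between $\lambda_n^{-1}\|\cdot\|_y$ and $\|\cdot\|_y$. For the second bound note that, by Cramer's rule, at most $r$ summands are needed in the definition of a gauge. Hence $F$ and $S_1^*$ generate a module whose saturation $F'$ satisfies a) for the $F_y'$. The rank of $F'$ is constant on connected components. As $X$ is connected, all $F_y'$ have the same dimension $k'>k$.

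Let $S$ be a system as in b). For $s\in S_n^*$ and lifts $z,z'$ of $y$ we can write
\[
s(z')=\sum c_as_a(z)+v\quad\mbox{with }s_a\in S_n^*,\ |c_a|\le\lambda_n^2,\ v\in F_y .
\]
Here $|v|\le B_2$ for a constant $B_2$ independent of $n$ and $\lambda$. Fix $c\in C^\times$ with $|c|BB_2\le1$. Then $\|cv\|_{S,z}\le1$. Therefore $S\cup cS_n^*$ is a $\max(\lambda,\lambda_n^2)$-system spanning the $F_y'$. Its elements are bounded independently of $n$ and $\lambda$, and so is its gauge on $F_y$ and on $F'_y/F_y$. This proves b) for the $F'_y$.

Thus rank $r$ is reached, and it remains to descend from $L$ to $C$. At the cost of a factor $\lambda$, we may assume that the system is the $\Gamma$-orbit of a finite set. Its elements then have coefficients in a closed $C$-subspace of $L$ of countable type. This subspace has a $\lambda$-orthogonal basis $(b_i)$ with $1\le|b_i|\le\lambda$. Write $s=\sum s_ib_i$ with $s_i$ defined over $C$. The $b_i$ remain $\lambda$-orthogonal over $\Omega_y$. Hence $\|s_i(z)\|\le\lambda\|s(z)\|$ for every norm on $V_y$ which is defined over $\Omega_y$. We apply this to $|\cdot|$ and to the gauges of the set of all $s_i$. It follows that this set is a full $\lambda^4$-system over $C$ which is $\lambda^2B$-bounded.
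\end{proof}

For a basis of $V$ on $Z_\infty$, let $g$ be the transition matrix on $Z_\infty\times_XZ_\infty$. Thus $g(z',z)$ converts coordinates at $z$ into coordinates at $z'$. The group $\tilde G=\Gamma\rtimes\Gal(\overline K/K)$ acts on $\hO(Z_\infty)$. From now on we let it act on rows and columns entry by entry. This action need not come from one on $V$.

\begin{prop}\label{unit}
Let $V$ satisfy condition ii) or iii) of theorem \ref{main}. After enlarging $K$ there are an atlas $Z^0\Subset Z$ and a basis of $V$ on $Z_\infty$ with the following properties. We have $|g|\le|p|^{-1/10}$, and $g\equiv g_0$ mod $p$ for a matrix $g_0$ over the $K$-affinoid $Z\times_XZ$. For every $\lambda>1$ there are $\tilde G$-stable sets $S$ of columns and $T$ of rows over $\hO(Z_\infty)$, bounded by $|p|^{-1/10}$, such that

i) $|u(z')g(z',z)s(z)|\le\lambda$ on $Z_\infty\times_XZ_\infty$ for all $u\in T$ and $s\in S$;

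ii) at every point of $Z_\infty$ we have $\sup|\det(u_as_b)_{1\le a,b\le r}|\ge1$, where $u_a\in T$ and $s_b\in S$.
\end{prop}

\begin{proof}
We begin with the atlas and the basis used so far. Enlarge $B$ so that the gauges in proposition \ref{bound} differ from the coordinate norms by at most the factor $B$. For such a set $S$, being a $\lambda$-system means that $\|g(z',z)s(z)\|_{S,z'}\le\lambda$ at all geometric points over $\Sigma$. This condition is unchanged if $g$ is altered by a matrix of norm $\le B^{-2}$. After enlarging $K$ and replacing $Z$ by some $Z_m$, both $g$ and $\det g^{-1}$ are this close to matrices over $Z\times_XZ$. Hence the $\tilde G$-translates of our systems are again $\lambda$-systems.

Taking unions, we obtain decreasing sequences $S_\nu$ and $D_\nu$ of full $\tilde G$-stable $\lambda_\nu$-systems on $Z^2$, for $V$ and for $\det V^*$. They are uniformly bounded in the sense of definition \ref{sys}, and $\lambda_\nu$ decreases to $1$. Consider the decreasing sequence of functions
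\[
\psi_\nu=\sup\{|\omega\det(s_1,\dots,s_r)|\;:\;\omega\in D_\nu,\ s_a\in S_\nu\}
\]
on $Z_C^2$. At points over $y\in\Sigma$ they converge to a number $\psi(y)>0$ which depends only on $y$. Replacing $D_\nu$ by $\{c\omega:|c|<c_0\}$ for a suitable real $c_0$, we achieve $\max_\Sigma\psi=1$. Then $\sup\psi_\nu\to1$.

Suppose that a connected component of $Z_C^1$ contains a point over some $y$ with $\psi(y)=1$. By lemma \ref{izumi}, at each of its divisorial points we have $\lim\psi_\nu\ge1$. In particular $\psi=1$ at every point of $\Sigma$ in its image. As $X_C$ is connected, we conclude that $\psi_\nu\ge1$ at all divisorial points of $Z_C^1$, for all $\nu$.

Now apply proposition \ref{reg}, ii) with $\Theta=1$ and $\lambda=\lambda_\nu$. Let $S_\nu'$ and $D_\nu'$ consist of the components of a sufficiently high level $m$ and their multiples by roots of unity. These sets are $\tilde G$-stable. The function $\psi'_\nu$ formed with them satisfies $\psi_\nu'\ge\psi_\nu$. It is the supremum of $|f|$ over a bounded subset of $\Oh(Z^2_{m,C})$. On $Z^1_m$ this subset is congruent mod $p$ to a bounded subset of a finite-dimensional space. Hence $\max(\psi_\nu',|p|)$ is a uniform limit of finite maxima, and so it is continuous. Since divisorial points are dense, $\psi_\nu'\ge1$ everywhere on $Z^1_C$.

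Let $T_\nu'$ be the set of rows $\omega\det(s_1,\dots,s_{r-1},\,\cdot\,)$ with $\omega\in D_\nu'$ and $s_a\in S'_\nu$. By Cramer's rule the pair $(S_\nu',T_\nu')$ satisfies ii) on $Z^1$. Let $u\in T'_{\nu'}$ and $s\in S'_{\nu''}$ with $\nu',\nu''\ge\nu$. Evaluating at lifts of points of $\Sigma$, we find on $Z^1_\infty\times_XZ^1_\infty$ that
\begin{equation}\label{e4}
|u(z')g(z',z)s(z)|\le\mu_\nu:=\lambda_\nu^{r+2}\sup\psi_\nu ,\qquad\mbox{and }\mu_\nu\to1 .
\end{equation}

It remains to make the entries small. Fix $\nu$ with $\mu_\nu^{r+1}\le|p|^{-1/10}$. Near every point of $Z^0_\infty$ there are square matrices $h$ with columns in $S_\nu'$ and $\tau$ with rows in $T_\nu'$ such that $|\det\tau h|>\mu_\nu^{-1}$. By compactness we can choose finitely many such neighbourhoods which come from rational subdomains of some $Z^1_m$ and form an atlas over a finite extension of $K$. On each of them we take the columns of $h$ as the new basis.

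We have $h^{-1}=(\tau h)^{-1}\tau$ and $|(\tau h)^{-1}|\le\mu_\nu^r$. By \eqref{e4}, the new transition matrix is bounded by $\mu_\nu^{r+1}$, and so are the new coordinates of $S'_{\nu'}$ and $T'_{\nu'}$ for all $\nu'\ge\nu$. These bounds persist under a small change of $h$. So we may assume that $h$ is defined over $K$ and at finite level, and then the new coordinate sets are stable under the new group $\tilde G$. Enlarging $K$ and the level once more, we find $g_0$.
\end{proof}

\section{Periodicity under Frobenius}

\begin{theorem}\label{frob}
Let $V$ be a $v$-bundle which has the properties stated in proposition \ref{unit}. Then $V$ contains an $\hO^+$-lattice $V^+$ such that, for some $\epsilon>0$, the module $V^+/p^\epsilon$ becomes trivial on a finite \'etale covering of $X_C$.
\end{theorem}

\begin{proof}
We first move the data to characteristic $p$. Choose a matrix $g^\flat$ over the tilt of $(Z_\infty\times_XZ_\infty)_{K_\infty}$ with $(g^\flat)^\sharp\equiv g_0$ mod $p^{4/5}$, where $\sharp$ is applied to the entries. The Galois group of this tower is
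\[
\Delta=(\Gamma\times\Gamma)\rtimes\Gal(K_\infty/K),
\]
and $|\gamma g^\flat-g^\flat|\le|p|^{4/5}$ for $\gamma\in\Delta$. Replace $S$ by the set of all columns $s$ over the tilt of $Z_{\infty,C}$ for which $s^\sharp$ is congruent mod $p^{4/5}$ to an element of $S$. Do the same with $T$. The products $ugs$ and $us$ change by at most $|p|^{3/5}$. So for $\lambda$ near $1$ the new sets satisfy i) and ii) of proposition \ref{unit}, with $g^\flat$ in place of $g$, and also $|us|\le\lambda$.

Let $R$ and $G$ be as in case (B) for $Z$. The new sets are open, so it suffices to consider elements $s$ which are defined over a finite Galois extension of $K_\infty^\flat$. Taking $p$-power roots, we find dual bases $(b_i)$ and $(b_i^*)$ for the trace form of this extension whose norms are arbitrarily close to $1$. We have $s=\sum b_i\Tr(b_i^*s)$, and $\Tr(b_i^*s)$ is a combination of conjugates of $s$. We replace $S$ by the $G$-orbits of these traces, and likewise $T$. For every $\lambda>1$ we thus obtain $G$-stable sets $S$ and $T$ over $R$, bounded by $|p|^{-1/9}$, such that everywhere
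\begin{equation}\label{e5}
|ug^\flat s|\le\lambda,\qquad|us|\le\lambda,\qquad\sup|\det(u_as_b)|>\lambda^{-1}.
\end{equation}

Let $\Phi$ raise all entries of a matrix to the $p$-th power. Put
\[
c=p\,8^r\quad\mbox{and}\quad\delta=|p|/4c^6 .
\]
Only finitely many points of $\Spa R$ lie over projections of Shilov points of $Z\times_XZ$. Fix a level $l$ for which proposition \ref{reg}, ii) holds at all of them with the constant $2$. Let $M$ be an integer to be chosen later, and take $\lambda$ with $\lambda^{p^M}\le2$. For $m\le M$ let $S_m$ and $T_m$ be the sets of components of level $l$ of $\Phi^m(S)$ and $\Phi^m(T)$.

At each of our finitely many points, the gauges of $\Phi^m(S)$ and $\Phi^m(T)$ are invariant norms. The elements of $S_m$ and $T_m$ have norm $\le2$ for them. Hence their entries are bounded by $2|p|^{-p^m/9}$. For $u\in T_m$ and $s\in S_m$, the functions
\begin{equation}\label{e6}
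u(z')\,\Phi^m(g^\flat)(z',z)\,s(z)\qquad\mbox{and}\qquad u(z)s(z)
\end{equation}
are bounded by $8$. Moreover $\sup|\det(u_as_b)|>1/2$ at every point, by \eqref{e5} and the expansion into components.

By proposition \ref{reg}, i) there are an open subgroup $\Delta'\subset\Delta$ and an integer $m_0$ such that, for $m_0\le m\le M$, the functions $f$ in \eqref{e6} satisfy $|\gamma f-f|\le\delta$ for all $\gamma\in\Delta'$. Here $m_0$ takes care of the variation of $g^\flat$, which contributes at most $4|p|^{(4/5-2/9)p^m}$. We also require $(2c^3)^{1/p^{m_0}}|p|^{-1/9}\le|p|^{-1/8}$. By lemma \ref{finite} below, the restrictions of the functions \eqref{e6} to $Z^0_\infty\times_XZ^0_\infty$ lie in finitely many balls of radius $4\delta$. The main point is that $\Delta'$, $m_0$ and these balls do not depend on $M$ and $\lambda$.

For given $m$ consider pairs $(\tau,h)$ of $r\times r$ matrices, where $\tau$ has rows in $T_m$ and $h$ has columns in $S_m$. The type of such a pair is the list of the balls containing the entries of $\tau h$. For each type $a$ which occurs, choose one pair $(\tau_a,h_a)$. The rational subdomain
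\[
U_a=\{|\det\tau_ah_a|\ge|p|\}\subset Z^0_\infty
\]
depends only on $a$, and the $U_a$ cover $Z_\infty^0$. To $m$ we attach the set of types which occur, together with the balls containing the entries of all matrices $\tau_a\Phi^m(g^\flat)h_b$. The number of possibilities is bounded independently of $M$. So for large $M$ there are integers $m_0\le m<m'\le M$ with the same data.

We denote the objects belonging to $m'$ by a prime, and we omit the indices $a,b$. On the disjoint union $U$ of the $U_a$ we have $|(\tau h)^{-1}|\le c/8$. On $U\times_XU$ put
\[
Q=h(z')^{-1}\Phi^m(g^\flat)h(z)=(\tau h)(z')^{-1}\cdot\tau(z')\Phi^m(g^\flat)h(z),
\]
and define $Q'$ in the same way. Then $|Q-Q'|\le4\delta c^2$. Put $n=m'-m$ and $q=p^n$. The matrix $A=\Phi^n(h)^{-1}h'$ satisfies
\[
\Phi^n(Q)=A(z')\,Q'\,A(z)^{-1}.
\]
The rows of $\Phi^n(\tau)$ and the columns of $\Phi^n(h)$ have norm $\le2^q$ for the gauges of $\Phi^{m'}(T)$ and $\Phi^{m'}(S)$. So $\Phi^n(\tau)h'$ and $\tau'\Phi^n(h)$ are bounded by $2^{q+2}\le8^q$. It follows that $|A|,|A^{-1}|\le c^q$.

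By Lang's theorem the equation $\Phi^n(J)=AJ$ has an invertible solution $J$ on a finite \'etale covering of $U$. From $|J|^q\le|A||J|$ and $|J^{-1}|^q\le|J^{-1}||A^{-1}|$ we get $|J|,|J^{-1}|\le c^2$. Note that this bound does not depend on the period $n$. The matrix $Q_0=J(z')^{-1}QJ(z)$ satisfies $\Phi^n(Q_0)=J(z')^{-1}Q'J(z)$, hence
\[
|\Phi^n(Q_0)-Q_0|\le4\delta c^6=|p| .
\]
After base change to $C^\flat$, it therefore differs by at most $|p|$ from a locally constant matrix with entries in $\F_q$.

Finally we return to characteristic zero. Put $k=\Phi^{-m}(hJ)$. By the choice of $m_0$ we have $|k|,|k^{-1}|\le|p|^{-1/8}$. Thus $k^\sharp$ is invertible, and its inverse is congruent to $(k^{-1})^\sharp$ mod $p^{5/8}$. The columns of $k^\sharp$ form a basis of $V$ on a pro-\'etale covering of $X_C$. Its transition matrix is
\[
k^\sharp(z')^{-1}g(z',z)k^\sharp(z)\equiv\Phi^{-m}(Q_0)^\sharp\bmod p^{1/3}.
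\]
This matrix is integral. So is its inverse, which is obtained by exchanging $z$ and $z'$. Hence it defines a lattice $V^+$. For $\epsilon=\min(1/3,p^{-m})$, its reduction modulo $p^\epsilon$ is a locally constant cocycle with values in $\GL_r(\F_q)$. Such a cocycle becomes trivial on a finite \'etale covering of $X_C$.
\end{proof}

\begin{lemma}\label{finite}
Let $Z^0\Subset Z$ be an atlas, $\Delta'\subset\Delta$ an open subgroup and $\delta>0$. Consider the functions $f$ on the tilt of $(Z_\infty\times_XZ_\infty)_{K_\infty}$ with $|f|\le8$ and $|\gamma f-f|\le\delta$ for all $\gamma\in\Delta'$. Their restrictions to $Z^0_\infty\times_XZ_\infty^0$ lie in finitely many balls of radius $4\delta$.
\end{lemma}

\begin{proof}
Choose $j$ with $1\times p^j\Gamma\subset\Delta'$. We can cover $Z^0\times_XZ^0_j$ by finitely many affinoids $W'\Subset W\subset Z\times_XZ_j$ which are charts via the first projection. It suffices to treat one such pair. Let $R$ and $R'$ be the rings of case (B) for $W$ and $W'$.

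Over $W$, the double tower is a pro-finite-\'etale covering of $\Spa R$ with group $p^j\Gamma$. By approximation we may assume that $f$ is defined on a finite Galois subcovering. There is a function $e$ of trace $1$ on it, and after taking a $p$-power root we have $|e|\le2$. Then $f_1=\Tr(ef)\in R$ satisfies $|f_1-f|\le2\delta$. Hence $|\gamma f_1-f_1|\le2\delta$ on a fixed open subgroup of $G$. By lemma \ref{tate} there is a level $n$, independent of $f$, with $|f-\pr_nf_1|\le4\delta$. The functions $\pr_nf_1$ form a bounded subset of $R_n$.

The reduction of $W_\infty$ is integral over that of $W$, and it is not changed by tilting. Therefore $W'\Subset W$ implies $\Spa R_n'\Subset\Spa R_n$. So $R_n\to R_n'$ is a compact operator over a locally compact field, and it maps bounded sets to precompact sets.
\end{proof}

This completes the proof of theorem \ref{main}.

\section{Vector bundles on projective varieties}

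For an algebraic variety, finite \'etale coverings and vector bundles are the same as for the associated proper rigid space. If $E\otimes\hO\cong V_\rho$, then every geometric fibre of $E$ is identified with the sections on $\tilde X$ by the choice of a point of $\tilde X$. This gives parallel transport along \'etale paths, cf.\ \cite{wu}.

\begin{cor}\label{proj}
Let $X$ be a smooth, projective and connected variety over $\oQ_p$, and let $E$ be a vector bundle on $X_C$. Then $E$ comes from a continuous representation of $\pi_1(X_C)$ if and only if its pullback to every smooth projective curve is semistable of degree zero. In this case $E$ satisfies condition iv) of theorem \ref{main}.
\end{cor}

\begin{proof}
If $E$ comes from a representation, so do its pullbacks to curves. These are semistable of degree zero by \cite{fa}, \S\,5; see also \cite{xu}. Conversely, the condition on curves implies that $E$ and $E^*$ are nef in the usual sense, see \cite{ha}. We check that $E$ is then nef in the sense of definition \ref{d1}. The same argument applies to $E^*$.

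Let $L$ be ample on $X$. Choose affinoids $U_i$ whose interiors cover $X_C$ and on which $L$ is trivial, with transition functions $f_{ij}$. For every $k\ge1$ the line bundle $\Oh_{\Pa(E)}(k)\otimes L$ is ample. So for some $n$, finitely many sections of $\Sym^{nk}E\otimes L^n$ have no common zero on $\Pa(E)$. They define semipositive metrics $\varphi_i$ on $E|_{U_i}$ with $\varphi_i/\varphi_j=|f_{ij}|^{1/k}$. This tends to $1$ uniformly as $k\to\infty$.
\end{proof}

For a curve $X$, recall from \cite{dw2} the category $\eB_X^\mu$ of bundles of slope $\mu$ which acquire strongly semistable reduction on a finite, possibly ramified covering. The subcategory $\eB_X^{ps}\subset\eB_X^0$ is defined by \'etale coverings and by reductions of degree zero on all components.

\begin{cor}\label{curve}
Let $X$ be a smooth, projective and connected curve over $\oQ_p$. Every semistable vector bundle of slope $\mu$ on $X_C$ lies in $\eB_X^\mu$. If $\mu=0$, it lies in $\eB_X^{ps}$.
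\end{cor}

\begin{proof}
Let $\mu=0$. In the proof of condition iv), the curve $Y$ and its affinoid covering can be defined over a finite extension of $\Q_p$. Hence so can the formal model. We take it with geometrically reduced special fibre, so that all functions bounded by $1$ on the members of the covering extend to its base change to $\Oh_C$. A proper formal curve is algebraic, and the bundle on it is algebraic by formal GAGA over $\Oh_C$, see \cite{fk}, chapter I, \S\,10. Its special fibre is trivial. So the given bundle lies in $\eB_X^{ps}$.

If $E$ has arbitrary slope $\mu$, choose a finite covering $\alpha:X'\to X$ with $\mu\deg\alpha\in\Z$, and a line bundle $L$ of degree $-\mu\deg\alpha$ on $X'_C$. Then $\alpha^*E\otimes L$ is semistable of degree zero, hence it lies in $\eB^{ps}_{X'}$. By \cite{dw2}, theorem 3, ii) the bundle $E$ lies in $\eB_X^\mu$.
\end{proof}

\begin{rem}
As far as we recall, a negative answer to Faltings' question was announced in the preprint \cite{ad}, for bundles whose reduction on a smooth model is stable but not strongly semistable. Such a statement is incompatible with corollary \ref{curve}, and the later paper \cite{xz} lists the question as open. Note that the model in condition iv) need not agree with the pullback of a given model, even at the generic points of the special fibre.
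\end{rem}

\end{document}
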